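\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\A}[1]{\mathbb A^{#1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\name}[1]{\textsc{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\pr}{pr}

\title[Embeddings of cylinders]{On the uniqueness of embeddings of cylinders\\ into affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y$ be a smooth affine variety over an algebraically closed field of characteristic zero. We show that any two closed embeddings of $Y\times\A m$ into $\A n$ differ by a tame automorphism of $\A n$ as soon as $n\ge 2\dim Y+m+15$. The theorem of \name{Kaliman} and \name{Nori-Srinivas} requires $n\ge 2\dim Y+2m+2$. Thus the codimension needed for uniqueness does not depend on $m$.

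In this range every automorphism of the cylinder extends to a tame automorphism of $\A n$. For finite $Y$ we find that the tame group is infinitely transitive on disjoint embedded affine spaces of a given codimension $\ge 15$.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section*{Introduction}

By a theorem of \name{Abhyankar-Moh} and \name{Suzuki} \cite{AM75,Su74}, every closed embedding of the line into the plane becomes linear after an automorphism of the plane. The same question for embeddings $\A m\to\A n$ is the \emph{Embedding Problem} of \name{Kraft}'s report \cite{Kr96}. More generally, one asks when $\Aut(\A n)$ is transitive on the closed embeddings of a given affine variety $X$.

After the work of \name{Craighero} \cite{Cr86} and \name{Jelonek} \cite{Je87}, it was shown in 1991 by \name{Kaliman} \cite{Ka91} and by \name{Nori} and \name{Srinivas} \cite{Sr91} that this is the case if $X$ is smooth and $n\ge2\dim X+2$. This is the range in which a general linear projection is still an embedding. The bound cannot be lowered for all $X$, since non-rational curves have inequivalent embeddings into $\A3$ \cite{ZC26}. Even for $X=\A m$ some hypothesis is needed, because of the recent counterexamples in codimension one \cite{OAI26}. For the case of lines in $\A 3$ we refer to \cite{WW26}.

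Our starting point is the survey of \name{Furter} and \name{Kraft} \cite{FK18}. It contains two results on the flexibility of the tame group, namely infinite transitivity on points and \name{Anick}'s approximation theorem \cite[\S\S15.5--15.6]{FK18}. It also uses the theorem of \name{Srinivas} to identify limits of affine spaces \cite[\S1.4]{FK18}. All these statements concern subvarieties of less than half the ambient dimension. In topology, on the other hand, balls and spheres are unknotted in codimension three whatever their dimension is, by \name{Zeeman} \cite{Ze63} and \name{Stallings} \cite{St63}. One would like to know if polynomial automorphisms are flexible enough for a statement of this kind.

We prove such a statement for cylinders over an arbitrary smooth affine variety. In the bound of \name{Kaliman} and \name{Nori-Srinivas}, a factor $\A m$ of $X$ has to be counted only once, at the price of a larger additive constant. Our constant $15$ comes from the method, and we do not reach the value $3$ suggested by topology.

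\section*{Outline and Main Results}

\subsection{Uniqueness of embeddings}
Throughout, $\kk$ denotes an algebraically closed field of characteristic zero. Varieties are reduced, but may be reducible. The group $\Tame(\A n)$ is generated by the affine and the triangular automorphisms. For two morphisms $f,g$ from an affine scheme to $\A n$ we write $f\sim g$ if $g=\varphi\circ f$ for some $\varphi\in\Tame(\A n)$.

\begin{theorem}\label{main}
Let $Y$ be a smooth affine variety of pure dimension $e$, not necessarily connected, and let $m\ge0$. If $n\ge2e+m+15$, then $\gamma\sim\gamma'$ for any two closed embeddings $\gamma,\gamma'\colon Y\times\A m\to\A n$.
\end{theorem}

Taking for $\gamma'$ the composition of $\gamma$ with an automorphism, we obtain the surjectivity of the restriction homomorphism of \cite[\S5.1]{FK18}.

\begin{corollary}
Let $X\subseteq\A n$ be a closed subvariety isomorphic to $Y\times\A m$, with $Y,m,n$ as above. Then every automorphism of $X$ extends to a tame automorphism of $\A n$.
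\end{corollary}

The case of a finite set $Y$ extends infinite transitivity from points to affine spaces.

\begin{corollary}
Let $n\ge m+15$. For every $k\geq 1$, the group $\Tame(\A n)$ is transitive on the $k$-tuples of closed embeddings $\A m\to\A n$ with pairwise disjoint images. In particular, the images can be mapped simultaneously onto parallel affine subspaces.
\end{corollary}

By \name{Serre}'s splitting theorem \cite{Se58}, a vector bundle on $Y$ is the sum of a bundle of rank $\le e$ and a trivial bundle. This gives the next result.

\begin{corollary}
Let $X$ be the total space of a vector bundle of constant rank on $Y$. Then $X$ has, up to tame automorphisms, a unique closed embedding of any given codimension $\ge2e+15$.
\end{corollary}

\subsection{Plan of the proof}
We first deform $\gamma$ into a standard embedding, by a variant of the \name{Alexander} trick (Section~\ref{deform}). The total space $\XX\subseteq\A n\times\A1$ of the deformation is again a cylinder, and we have to compare its sections $t=0$ and $t=1$.

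We then choose coordinates in which $\partial/\partial t$ is nowhere tangent to $\XX$ (Section~\ref{compress}). This is an algebraic analogue of the compression theorem of \name{Rourke-Sanderson} \cite{RS01}. It is proved one coordinate at a time, in the spirit of the removal of singularities of \name{Gromov-Eliashberg} \cite[\S2.1]{Gr86}.

Let $B\subseteq\OO(\XX)$ be generated by $x_1,\dots,x_{n-1}$. On a hypersurface $T=0$ with $T\in t+B$, the maps $(x_1,\dots,x_{n-1},x_n+\alpha t)$, $\alpha\in\kk$, are all equivalent. Each of these maps allows us to move the hypersurface away from its own double locus (Section~\ref{exchange}). The moves are put together as in \name{Quillen}'s patching argument \cite{Qu76} (Section~\ref{final}).

The main difficulty is to find enough $T\in t+B$ which are coordinates of the cylinder $\XX$. The double points of $(x_1,\dots,x_{n-1})$ form a graph without cycles (Section~\ref{graph}), an idea which comes from \name{Zeeman}'s sunny collapsing \cite{Ze63}. This solves the problem on reduced strata. The remaining nilpotent errors are removed by automorphisms of $\XX$, as in \cite{An83,EMV07} (Section~\ref{words}).

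\section{Preliminaries}

\subsection{Generic elements}\label{generic}
The existence of a product of affine and triangular automorphisms, of given length and degrees, which sends $\gamma$ to $\gamma'$ amounts to the solvability of a finite system of polynomial equations. Hence we may enlarge $\kk$, and we assume from now on that it has infinite transcendence degree.

A finite family of scalars is \emph{generic} if it is algebraically independent over a finitely generated subfield over which all previous data are defined. We will use the following symmetry: if $a$ is generic and $b$ is then chosen generic, then $a$ is still generic over the field generated by $b$ and the data preceding $a$.

\subsection{Exchanges and conductors}
If $f$ and $g$ differ only in one component, and if the difference belongs to the algebra generated by the other components, then $f\sim g$. We call this an \emph{exchange}.

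For a finite morphism $h\colon V\to\A r$, the \emph{conductor} is the largest ideal of $\OO(V)$ contained in $\kk[h]$. We denote its zero set by $\Delta(h)$. By \name{Nakayama}'s Lemma, $\Delta(h)$ consists of the points where $dh$ is not injective and of the points which share their image with another point.

The next lemma is the classical argument, cf.\ \cite{Ka91,Sr91}.

\begin{lemma}\label{KNS}
Let $f,g\colon X\to\A n$ be closed embeddings of a smooth variety of dimension $d$, and let $Z\subseteq X$ be a closed subscheme of dimension $e$. If $n\ge\max(2e+2,e+d+1)$, then $f|_Z\sim g|_Z$.
\end{lemma}
\begin{proof}
Apply generic linear maps to $f$ and to $g$, and set
\[h_j:=(g_1,\dots,g_{j-1},f_{j+1},\dots,f_n).\]
Consider the pairs of distinct points of $Z$, the tangent directions of $X$ at the points of $Z$, and the boundary points of $(f,g)(Z)$ in $\PP^n\times\PP^n$. They form varieties of dimension $<n-1$, and each of their points determines two directions in $\kk^n$, one for $f$ and one for $g$. None of these points satisfies the $n-1$ generic linear conditions given by $h_j$. So $h_j|_Z$ is injective, unramified and finite, hence a closed embedding. Now make $n$ exchanges.
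\end{proof}

\subsection{Generic coordinates}
Let $U$ be a smooth affine variety, $r\ge2$, and let $x_1,\dots,x_r$ be the coordinates of $\A r\times U$ over $U$. A \emph{shear} is an automorphism $x\mapsto x+hb$ where $b\in\kk^r$, $h\in\OO(U)[x]$ and $\partial_bh=0$. Let $\mathfrak g$ be the space of vector fields $\zeta=\sum\zeta_i\partial_i$, $\zeta_i\in\OO(U)[x]$, of divergence zero. It is spanned by the fields $h\partial_b$ of the shears (\cite{And90}, cf.\ \cite[\S15.7]{FK18}). Its elements are the fields $\zeta_i=\sum_j\partial_j\omega_{ij}$ with a skew-symmetric matrix $\omega$. Integrating in $x_r$, respectively interpolating $\omega$, we get:
\begin{itemize}
\item[(V1)] The components $\zeta_1,\dots,\zeta_{r-1}$ of $\zeta\in\mathfrak g$ can be prescribed arbitrarily.
\item[(V2)] At finitely many points one can prescribe the values of $\zeta\in\mathfrak g$ and the traceless matrices $(\partial_j\zeta_i)$.
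\end{itemize}

Let $\mathcal T$ be a variety of configurations, each of which involves at most $N$ points of $\A r\times U$. Consider $\nu$ regular equations in the configuration and in the jets of order $<N$ of a coordinate system $x$ at these points. We call the equations \emph{independent} if, at every solution, their linearization along the variations $x+\varepsilon\zeta(x)$ maps $\mathfrak g$ onto $\kk^\nu$. The following is a form of \name{Kleiman}'s transversality theorem, cf.\ \cite[\S1]{AFKKZ}.

\begin{lemma}\label{GP}
For every $N$ there is a family $g_a$ of products of shears, parametrized by an affine space, with the following property. For generic $a$, the solutions in $\mathcal T$ of $\nu$ independent equations, written in the coordinates $x\circ g_a$, form a set of dimension $\le\dim\mathcal T-\nu$.
\end{lemma}
\begin{proof}
Say that a family \emph{spans} at the parameter $a$ and at a finite set $\Psi$ if the fields $(\partial g_a/\partial a_i)\circ g_a^{-1}$ generate the jets of order $<N$ of $\mathfrak g$ at $\Psi$. Since $\omega$ can be interpolated in bounded degree, there is a product $w_b$ of one-parameter groups of shears which spans at $b=0$ for all $\Psi$ with $|\Psi|\le N$. Put $g_a:=w_{b_1}\circ\dots\circ w_{b_l}$ where $l>N(r+\dim U)$.

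This family spans at $\Psi$ as soon as one factor $w_{b_i}$ spans at $(w_{b_1}\cdots w_{b_{i-1}})^{-1}(\Psi)$. Given $\Psi,b_1,\dots,b_{i-1}$, the latter fails only on a proper closed set of $b_i$. Hence the bad pairs $(\Psi,a)$ have codimension $\ge l$, and there is a dense open set $\Omega$ of parameters where the family spans for all $\Psi$. For every configuration the equations define a subset of codimension $\geq\nu$ in $\Omega$. The claim follows by counting dimensions in $\mathcal T\times\Omega$.
\end{proof}

The proof also applies if $g_a$ is followed by a generic linear change. Coordinates obtained in this way, for a sufficiently large $N$, are called \emph{generic coordinates}.

\section{Deformation to the Standard Embedding}\label{deform}

\subsection{Notation}
For $m\le1$ the theorem follows from Lemma~\ref{KNS}, applied with $Z=X$. So let $m\ge2$, and put
\[
X:=Y\times\A m,\quad \XX:=X\times\A1,\quad \OO:=\OO(\XX),\quad D:=\dim\XX=e+m+1 .
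\]
The codimension $c:=n-e-m=n+1-D$ satisfies $c\ge e+15$. The coordinates of $\A m$ and $\A1$ are $u=(u_1,\dots,u_m)$ and $t$. A generic projection gives a closed embedding $\iota_Y\colon Y\to\A{2e+1}$, and we define $\gamma_0(y,u):=(\iota_Y(y),u,0)\in\A n$. We have to show that $\gamma\sim\gamma_0$ for every closed embedding $\gamma$.

\subsection{The deformation}
\begin{proposition}\label{alexander}
There is a closed embedding $\Gamma\colon\XX\to\A n\times\A1$ over $\A1$ whose fibers satisfy $\Gamma_0=\gamma_0$ and $\Gamma_1\sim\gamma$.
\end{proposition}
\begin{proof}
Write $\gamma=(z,w)$, where $z$ has $2e+1$ components and $w$ has $r>m$ components. By Lemma~\ref{KNS} we can assume that $\gamma\equiv\gamma_0$ modulo $(u)^2$. Keeping this congruence, we will arrange that the ideals $(w)$ and $(u)$ of $\OO(X)$ are equal.

Let $I$ be the ideal of $\iota_Y(Y)$. For $i=1,\dots,r-1$ in turn, add to $w_i$ a generic linear combination of generators of $(I,w_j:j\ne i)^2$, a polynomial in the other components. The base locus is $Y\times0$. By \name{Bertini}'s theorem the zero set of $w_1,\dots,w_{r-1}$ is then the disjoint union of $Y\times0$ and a smooth variety $Y'$ of dimension $\le e$. It is embedded into $\A{2e+2}$ by $(z,w_r)$. After replacing $z$ by $z+w_rb$ with a generic vector $b$, it is embedded by $z$ alone. So we can add to $w_r$ a polynomial in $z$ belonging to $I^2$ and obtain $w_r=1$ on $Y'$. Now $(w)=(u)$.

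Define $\Gamma(y,u,t):=(z(y,tu),\,t^{-1}w(y,tu),\,t)$. The substitution $u\mapsto tu$ identifies the algebra $\OO(X)[t,u/t]$ with $\OO$. Since $\OO(X)=\kk[z,w]$ and $(w)=(u)$, this algebra is generated by $z$, $w/t$ and $t$. Hence $\Gamma$ is a closed embedding.
\end{proof}

From now on we regard $\XX$ as a subvariety of $\A n\times\A1$.

\section{A Good Projection}\label{compress}

\subsection{The statement}
\begin{proposition}\label{proj}
After an automorphism of $\A n\times\A1$ over $\A1$ which is tame on every fiber, the following holds for $F:=(x_1,\dots,x_{n-1})|_\XX$.
\begin{enumerate}
\item $F$ is finite, and $(F,x_n)\colon\XX\to\A n$ is unramified.
\item For $k\ge2$, the variety $M_k$ of $k$-tuples of distinct points with the same image under $F$ has dimension $\le D-(k-1)(c-2)$.
\item $\dim\Delta(F)\le D-c+2$.
\end{enumerate}
\end{proposition}

The proof occupies this section. Every vector bundle on $\XX=Y\times\A{m+1}$ is pulled back from $Y$ (\name{Lindel} \cite{Li81}). So the conormal bundle, which has rank $c\ge e+2$, has a free summand of rank two \cite{Se58}. This gives $h_1,h_2\in I(\XX)$ whose differentials are independent at every point of $\XX$. For a vector field $\xi$ on $\A n\times\A1$ we put
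\[\ell(\xi):=(\xi h_1,\xi h_2)|_\XX\in\OO^2 .\]
If $\ell(\xi)$ is unimodular, then $\xi$ is nowhere tangent to $\XX$.

Choose generic coordinates $x_1,\dots,x_n$ over $U=\A1$, and define
\[
\pi_j:=(x_{j+1},\dots,x_n,t),\qquad L_j:=\sum_{i\le j}\kk[\pi_i]\,\ell(\partial_i)\subseteq\OO^2 .
\]
Note that $L_j$ is a $\kk[\pi_j]$-module.

\subsection{A stratification}
A \emph{relation of level $j$} is a nonempty finite set $\Psi\subseteq\XX$ contained in one fiber of $\pi_j$, together with nonzero linear forms $\lambda_p$ on $\kk^2$ for $p\in\Psi$, such that
\begin{equation}\label{rel}
\sum_{p\in\Psi'}\lambda_p\bigl(\ell(\partial_i)(p)\bigr)=0\quad\text{for $1\le i\le j$ and every fiber $\Psi'$ of $\pi_i|_\Psi$.}
\end{equation}

\begin{lemma}\label{relations}
For $1\le j\le D+2$, the points which occur in a relation of level $j$ lie in a closed set of dimension $\le D+1-j$.
\end{lemma}
\begin{proof}
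Fix $k=|\Psi|$ and the partitions of $\Psi$ into fibers, and let $k_i$ be the number of fibers of $\pi_i|_\Psi$. The $k$ points with a common value of $t$, together with the $\lambda_p$ up to a common factor, depend on $k(D+1)$ parameters. For each $i\le j$ we have $k_i$ equations \eqref{rel}, and $k-k_i$ equations saying that $x_{i+1}$ is constant on the fibers of $\pi_i|_\Psi$. Each of $x_{j+2},\dots,x_n$ gives $k-1$ equations. The total is $(k-1)(n-1)+j$.

Since $t$ is a submersion on $\XX$, the covector $\lambda_p(dh_1,dh_2)$ is not a multiple of $dt$. Hence the equations are independent by (V2). For $k\le2D+4$, Lemma~\ref{GP} bounds the dimension of the set of solutions by
\[D+1-j-(k-1)(c-3).\]

It remains to show that every relation has at most $D+2$ points. This is clear in level $0$. A relation of level $j$ is a union of relations of level $j-1$. If it had more than $D+2$ points, then by induction some partial union would have $k$ points with $D+2<k\le2D+4$. This union satisfies all the equations except possibly \eqref{rel} for $i=j$. That is impossible, because $D+2-j-(k-1)(c-3)<0$.
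\end{proof}

\begin{lemma}\label{strata}
There is a decreasing sequence of closed sets $\Sigma_j\subseteq\XX$, with $\Sigma_j=\XX$ for $j\le1$ and $\Sigma_j=\emptyset$ for $j\ge D+2$, such that for $1\le j\le n$:
\begin{enumerate}
\item $\pi_j$ is finite on $\Sigma_{j-2}$;
\item $I(\Sigma_j)^N\OO^2\subseteq L_j+I(\Sigma_{j-1})\OO^2$ for some $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct $\Sigma_j$ for $2\le j\le D+2$ with $\dim\Sigma_j\le D+1-j$. It will depend on the generic linear change only through the flag $V_i:=\langle\partial_1,\dots,\partial_i\rangle$, $i\le j$.

By induction $\pi_{j-2}$ is finite on $\Sigma_{j-2}$, and the points at infinity of the image form a set of dimension $\le D+2-j$. This set misses the generic line $\PP(V_j/V_{j-2})$ of $\PP(V_n/V_{j-2})=\PP^{n-j+1}$, because $n>D+2$. This proves (1).

Thus $\OO^2/(L_j+I(\Sigma_{j-1})\OO^2)$ is a finite $\kk[\pi_j]$-module. Let $\Sigma_j\subseteq\Sigma_{j-1}$ be the inverse image of its support. Then (2) holds. Consider a component of $\pi_j(\Sigma_{j-1})$ of dimension $D+2-j$. Over a general point of it, the fiber $\Psi$ of $\Sigma_{j-1}$ is reduced, and it contains no relation of level $j$ by Lemma~\ref{relations}. A nonzero linear form on $(\kk^2)^\Psi$ vanishing on $L_j$ would define such a relation. So this point is not in the support, and $\dim\Sigma_j\le D+1-j$.

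The cases $j=1$ and $j>D+2$ are now obvious.
\end{proof}

\subsection{Proof of Proposition~\ref{proj}}
(a) We construct a triangular derivation $\partial=\partial_t+\sum_iq_i\partial_i$ with $q_i\in\kk[\pi_i]$. Such a derivation has invariants $x_i'=x_i-Q_i$, where $Q_i=\int_0^tq_i\,dt$ is computed in $\kk[\pi_i]=\kk[x'_{i+1},\dots,x'_n,t]$. It equals $\partial/\partial t$ in the coordinates $(x',t)$.

We start with $\partial=\partial_t$ and make steps $j=n,n-1,\dots,1$, where step $j$ changes only $q_1,\dots,q_j$. Put $x'_{>j}:=(x'_{j+1},\dots,x'_n)$. The following will hold before step $j$; it is trivial for $j=n$.
\begin{itemize}
\item[(i)$_j$] $\ell(\partial)$ is congruent modulo $I(\Sigma_j)$ to a unimodular vector of $\OO^2$.
\item[(ii)$_j$] $x'_{>j}$ is finite on $\Sigma_{j-1}$.
\item[(iii)$_j$] For $k\le D+2$, the $k$-tuples of points of $\XX$ with distinct values of $t$ and equal values of $x'_{>j}$ form a set of dimension $\le kD-(k-1)(n-j)$.
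\end{itemize}
By (i)$_j$ we have $\ell(\partial)=(1-a,b)$ in a suitable basis of $\OO^2$, with $a,b\in I(\Sigma_j)$. This is congruent modulo $I(\Sigma_j)^N$ to the unimodular vector $(1-a,\,b(1-a^N)+a^N)$. By Lemma~\ref{strata}(2) we can change $q_1,\dots,q_j$ so that (i)$_{j-1}$ holds.

By (ii)$_j$ there is a monic polynomial $a_j\in\kk[x'_{>j}][t]$ vanishing on $\Sigma_{j-1}$. We add $a_j\varphi$ to $q_j$, where $\varphi\in\kk[t]$ is generic of large degree. This preserves (i)$_{j-1}$. Now $Q_j$ has large degree in $t$ and constant leading coefficient. On $\Sigma_{j-2}$ the function $x_j$ satisfies an integral equation over $\kk[x'_{>j},t]$, by Lemma~\ref{strata}(1), and this equation does not depend on $\varphi$. Substituting $x_j=x'_j+Q_j$ we get an integral equation for $t$ over $\kk[x'_{>j-1}]$. This gives (ii)$_{j-1}$.

For a tuple as in (iii)$_j$, with values $t_1,\dots,t_k$, the $k-1$ linear forms $\varphi\mapsto\int_{t_1}^{t_i}a_j\varphi\,dt$ are independent. Indeed, by \name{Hermite} interpolation there is a polynomial of bounded degree with prescribed values at the $t_i$ whose derivative is divisible by $a_j$. Since $\varphi$ is generic, (iii)$_{j-1}$ follows.

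(b) At the end, $x'\colon\XX\to\A n$ is finite and unramified. Distinct points of a fiber have distinct values of $t$. Hence the $k$-tuples of distinct points of a fiber form a set of dimension $\le D-(k-1)(c-1)$, which is empty for $k\ge D+2$.

Finally, we replace $x'$ by generic coordinates $x$ of $\A n$, taking a point for $U$. Then $F$ is finite. By (V1) and Lemma~\ref{GP}, the tuples in $M_k$ having $l$ distinct images under $x'$ form a set of dimension at most
\[lD-(k-l)(c-1)-(l-1)(n-1)\le D-(k-1)(c-2).\]
It suffices to apply this for $k\le D+2$. In the same way, the tangent directions of $\XX$ killed by $dF$ form a set of dimension $\le2D-1-(n-1)=D-c+1$. \qed

\section{The Graph of Double Points}\label{graph}

\subsection{A fibration of the source}
We fix $F$ as in Proposition~\ref{proj} and put $\Delta:=\Delta(F)$. Then $\dim\Delta\le m-2$.

We choose generic coordinates $u_1,\dots,u_m$ of $\XX$ over $U=Y\times\A1$. Here the final linear change is taken of the form $u\mapsto Au+bt$, with a generic matrix $A$ and a generic vector $b$. Put
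\[R:=\OO(Y)[u_1,\dots,u_{m-1}],\quad S:=\operatorname{Spec}R,\quad v:=u_m .\]
Then $\OO=R[t,v]$, and $\pr\colon\XX=S\times\A2\to S$ denotes the projection.

\begin{lemma}\label{finite}
Let $Z\subseteq\XX$ be closed of dimension $\le m-1$, and defined over a field over which $(A,b)$ is generic. Then $Z$ is finite over $S$. In particular, $\Delta$ is finite over $S$.
\end{lemma}
\begin{proof}
The boundary of $Z$ in $Y\times\PP^{m+1}$ projects to a subset of dimension $\le m-2$ of the hyperplane $\PP^m$ at infinity. The center of $\pr$ is a generic line in this hyperplane, and so it misses this subset.
\end{proof}

\subsection{The graph is a forest}
Consider the bipartite graph with vertices $S\sqcup F(\Delta)$ and edges $\Delta$, where $x\in\Delta$ joins $\pr(x)$ to $F(x)$.

\begin{lemma}\label{forest}
The connected components of this graph are trees of bounded size.
\end{lemma}
\begin{proof}
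The degrees of the vertices are bounded, since $F$ and $\pr|_\Delta$ are finite. Consider distinct edges $x_1,z_1,\dots,x_k,z_k$ with $F(x_i)=F(z_i)$. They depend on at most $k(m-2)$ parameters. A condition $\pr(z_i)=\pr(x_{i+1})$ contains $m-1$ equations in $u_1,\dots,u_{m-1}$, and all these equations are independent by (V1). A cycle satisfies $k$ such conditions, and a path satisfies $k-1$. By Lemma~\ref{GP} there are no cycles with $k\le m$ and no paths with $k=m$. The claim follows.
\end{proof}

The components of the graph divide $S$ into finite \emph{classes}. A subset of $S$ is \emph{saturated} if it is a union of classes. For $Z\subseteq S$ we put $\Delta_Z:=\Delta\cap\pr^{-1}(Z)$, with the reduced structure. The saturation of $Z$ is obtained by iterating $Z\mapsto Z\cup\pr(F^{-1}F(\Delta_Z))$ a bounded number of times. Hence the saturation of a closed set is closed, of the same dimension.

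\subsection{Transversality}
For $x\in\XX$ let $V_x\subseteq T_x\XX$ be the tangent plane to the fiber of $\pr$.

\begin{lemma}\label{trans}
Let $C\subseteq F(\Delta)$ be a smooth locally closed subvariety, $C'\to C$ an \'etale morphism with $C'$ irreducible, and $x_1,\dots,x_k\colon C'\to\Delta$ pointwise distinct lifts. Then, at a general point of $C'$, the following map is injective:
\[TC\oplus\bigoplus_iV_{x_i}\to\kk^{n-1},\qquad(\eta,(\xi_i))\mapsto\eta-\sum_idF(\xi_i).\]
\end{lemma}
\begin{proof}
Put $M_1:=\Delta$, $\delta_k:=D-\max(k-1,1)(c-2)$ and $\nu_k:=\delta_k-m+2k$. Then $\dim M_k\le\delta_k$, and $\nu_k<0$ because $c\ge e+15$. Let $W_x\subseteq T_x\XX$ be the tangent space to the factor $\A{m+1}$. The kernel of $dF$ has dimension $\le1$, so the map $\sum dF\colon\bigoplus_i W_{x_i}\to\kk^{n-1}$ has rank $\ge m$. Stratify the finitely many nonempty $M_k$ into smooth pieces on which this rank is constant. None of this depends on the choice of the coordinates $u$.

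Assume that the lemma fails. After shrinking $C'$, the kernel has a nonzero section $(\eta,(\xi_i))$. We discard the indices with $\xi_i=0$ and shrink again. Then $k\ge1$, the $\xi_i$ have no zeros, $(x_i)$ stays in one stratum, and $\eta$ is either zero or has no zeros.

Let $\eta=0$. The configurations $(x_i,\xi_i)$ with $0\ne\xi_i\in W_{x_i}$ and $\sum dF(\xi_i)=0$ depend on at most $\delta_k+k(m+1)-m$ parameters. The $k(m-1)$ equations $\xi_iu_j=0$, $j<m$, are independent by (V1). Since $\nu_k<0$, they have no solution.

Let $\eta\ne0$. Along a formal integral curve of $\eta$ we get curves $x_i(s)$ with $x_i'(0)\ne0$ and vectors $\xi_i(s)\in W_{x_i(s)}$ with $\xi_i(0)\ne0$, such that
\[\sum_idF(\xi_i(s))=(F\circ x_1)'(s).\]
Truncate $x_i(s)$ modulo $s^{N+1}$ and $\xi_i(s)$ modulo $s^N$. Such jets in a given stratum depend on at most $(N+1)\delta_k+N(k(m+1)-m)$ parameters. The coefficient of $s^l$ in $\xi_i(s)g$ is a linear form in $g\in\OO$, supported at $x_i(0)$ and of order exactly $l+1$. So the $Nk(m-1)$ equations expressing $\xi_i(s)u_j\equiv0$ modulo $s^N$, $j<m$, are independent by (V1). The solutions have dimension $\le\delta_k+N\nu_k$, which is negative for $N=D+1$.
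\end{proof}

\section{Coordinates Modulo a Subalgebra}\label{words}

\subsection{The module of errors}
Put $B:=\kk[F]\subseteq\OO$, let $\mathfrak c$ be the conductor, and consider the finite $B$-module $M:=\OO/B$. For an ideal $\mathfrak a\subseteq R$ we denote by $[\mathfrak a]\subseteq M$ the image of $\mathfrak a\OO$.

Let $Z\subseteq S$ be closed and saturated, and let $\mathfrak b_Z\subseteq B$ be the ideal of $F(\Delta_Z)$. The ideals $\mathfrak b_Z\OO+\mathfrak c$ and $I(Z)\OO+\mathfrak c$ have the same zero set $\Delta_Z$. Hence the filtrations $[I(Z)^N]$ and $\mathfrak b_Z^NM$ of $M$ are cofinal, and so are $[\mathfrak aI(Z)^N]$ and $\mathfrak b_Z^N[\mathfrak a]$. The \name{Artin-Rees} Lemma shows that, given $\mathfrak a$ and $N'$,
\begin{equation}\label{AR}
[\mathfrak a]\cap[I(Z)^N]\subseteq[\mathfrak a\,I(Z)^{N'}]\quad\text{for all large }N.
\end{equation}

\subsection{Solving on a reduced stratum}
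\begin{proposition}\label{linear}
Let $Z_0\subsetneq Z$ be closed saturated subsets of $S$. There is a closed saturated $Z'$ with $Z_0\subseteq Z'\subsetneq Z$ such that, for every $N'$ and all large $N$,
\[I(Z')^N\OO\subseteq B+I(Z')^{N'}+I(Z)\OO .\]
\end{proposition}
Note that the middle term is an ideal of $R$, and not of $\OO$.

\begin{proof}
(a) Put $r:=\dim(Z\setminus Z_0)$. Let $H\subseteq M/[I(Z)]$ be the image of the ideal of $\Delta_Z$. It is a finite $B$-module supported on $F(\Delta_Z)$. Let $C\not\subseteq F(\Delta_{Z_0})$ be a component of $F(\Delta_Z)$ of dimension $r$, and let $\zeta\in C$ be a general point. We claim that $H$ vanishes at $\zeta$.

Let $x_1,\dots,x_k$ be the points of $F^{-1}(\zeta)$. At $x_i$ the variety $Z\times\A2$ is smooth, and $\Delta_Z$ is \'etale over $Z$ and over $C$. So the formal germ of $Z\times\A2$ at $x_i$ has coordinates $(z,w_i)\in C\times\A2$ in which $\Delta_Z=\{w_i=0\}$ and $F$ is a map $F_i$ with $F_i(z,0)=z$. By Lemma~\ref{trans},
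\[(z,w_1,\dots,w_k)\mapsto z+\sum_i\bigl(F_i(z,w_i)-z\bigr)\]
is a formal immersion, and it restricts to $F_i$ on the $i$th germ. If $h\in\OO$ vanishes on $\Delta_Z$ and has germs $h_i$, then $\sum_ih_i(z,w_i)$ is the pull-back of a formal function $\hat b$ at $\zeta$. We get $\hat b\circ F_i=h_i$ for all $i$, proving the claim.

(b) Define $Z'$ as the union of $Z_0$ and the saturation of a closed subset of $Z$ of dimension $<r$. If this subset is large enough, then $H$ is supported on $F(\Delta_{Z'})$, and $\Delta^\circ:=\Delta_Z\setminus\Delta_{Z'}$ is finite and \'etale over $Z\setminus Z'$ and over $F(\Delta^\circ)$.

The two traces define operators $P_1,P_2$ on the functions on $\Delta^\circ$: $(P_1h)(x)$ and $(P_2h)(x)$ are the sums of $h$ over the edges through $\pr(x)$ and through $F(x)$. On each tree we have $P:=P_1+P_2=E^{T}E$, where $E$ is the incidence matrix of vertices and edges. Removing leaves one sees that $E$ is injective, so $P$ is an invertible rational matrix. Only finitely many trees occur, by Lemma~\ref{forest}. Hence there is a polynomial $q$ such that
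\begin{equation}\label{trace}
h=P_1\,q(P)h+P_2\,q(P)h\quad\text{for all }h\in\OO(\Delta^\circ).
\end{equation}

(c) Put $J:=I(Z')\OO(\Delta_Z)$. The first trace is an $R$-linear map from the finite $R$-module $\OO(\Delta_Z)$ to $\OO(Z\setminus Z')$, so a fixed power of $I(Z')$ multiplies its image into $\OO(Z)$. Thus, for every $l$ and all large $N$, the elements of $P_1(J^N)$ are restrictions of elements of $I(Z')^l$. In the same way the elements of $P_2(J^N)$ are restrictions of elements of $\mathfrak b_{Z'}^l$. Here we use that $J$ and $\mathfrak b_{Z'}\OO(\Delta_Z)$ have the same radical.

Now let $h\in I(Z')^N\OO$ with $N\gg l\gg N'$. By \eqref{trace} there are $a\in I(Z')^l$ and $b\in\mathfrak b_{Z'}$ such that $h-a-b$ vanishes on $\Delta_Z$. The class of $h-a$ in $M/[I(Z)]$ therefore belongs to $H$. It also belongs to a high power of $\mathfrak b_{Z'}$ times this module. Since $H$ is killed by a power of $\mathfrak b_{Z'}$, the class is zero by the \name{Artin-Rees} Lemma.
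\end{proof}

\subsection{Removing nilpotent errors}
Let $\OO=R[T,V]$. A \emph{letter} with \emph{coefficient} $a\in R$ is a change of coordinates
\[(T,V)\mapsto\bigl(T+a(V+\theta T)^l,\ V-\theta a(V+\theta T)^l\bigr),\qquad\theta\in\kk,\ l\ge0 .\]
For $\theta=l=0$ it is the \emph{translation} $(T+a,V)$. A \emph{word} $g$ is a finite sequence of letters. Applying them successively to $(t,v)$ we obtain coordinates $(T_g,V_g)$ of $\OO$ over $R$. The \emph{error} of $g$ is the class $\epsilon(g)\in M$ of $T_g-t$.

\begin{proposition}\label{prolong}
Let $Z_0\subseteq S$ be closed and saturated. For every $N'$ there is an $N$ with the following property. Every word with error in $[I(Z_0)^N]$ can be extended to a word with error zero, by appending letters with coefficients in $I(Z_0)^{N'}$.
\end{proposition}
\begin{proof}
Assume first that $\epsilon(g)\in[\mathfrak a]$ for some ideal $\mathfrak a\subseteq R$. The powers of the forms $V+\theta T$ span $\kk[T,V]$. So $-\epsilon(g)$ is the class of a sum $\sum a_i(V_g+\theta_iT_g)^{l_i}$ with $a_i\in\mathfrak a$. Appending the corresponding letters we get a word with error in $[\mathfrak a^2]$. By iteration, letters with coefficients in $\mathfrak a$ bring the error into $[\mathfrak a^l]$ for any given $l$.

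Starting from $S$ and applying Proposition~\ref{linear} repeatedly, we obtain a finite chain $Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_r=S$ in which every pair $(Z',Z)=(Z_j,Z_{j+1})$ satisfies its conclusion. Let $\epsilon(g)\in[I(Z_j)^{N_j}]$ with $N_j\gg l\gg N'$. A translation with coefficient in $I(Z_j)^l$ brings the error into $[I(Z_{j+1})]\cap[I(Z_j)^l]$. By \eqref{AR} it then lies in $[\mathfrak a]$ for $\mathfrak a:=I(Z_{j+1})I(Z_j)^{N'}$. The number $N_j$ does not depend on $g$. By the first paragraph we can now bring the error into $[I(Z_{j+1})^{N_{j+1}}]$ and continue. Since $I(Z_r)=0$, the claim follows with $N:=N_0$.
\end{proof}

\section{Moving a Hypersurface Locally}\label{exchange}

\subsection{The statement}
For $\alpha\in\kk$ we put $\Pi_\alpha:=(F,x_n+\alpha t)\colon\XX\to\A n$.

\begin{proposition}\label{local}
Let $\Phi\subseteq S$ be finite. There exist $\alpha\in\kk$ and $s\in R$ without zeros on $\Phi$ such that the following holds. If $\iota,\iota'\colon S\times\A1\to\XX$ are closed embeddings over $S$ which are congruent modulo $s$, then $\Pi_\alpha\circ\iota\sim\Pi_\alpha\circ\iota'$.
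\end{proposition}

The idea is to exchange the components one by one. For this the double loci of the intermediate maps must stay away from $\Phi$ after projection to $S$, so we have to control them at infinity.

Put $\XX_\Phi:=\pr^{-1}(\Phi)$, a finite union of planes. The set $\Delta_\Phi$ is finite, and $(F,x_n,t)$ is an embedding. Each partner of a point of $\Delta_\Phi$ under $F$, and each kernel of $dF$ at such a point, excludes at most one value of $\alpha$. So $\Delta(\Pi_\alpha)\cap\XX_\Phi=\emptyset$ for generic $\alpha$.

After a generic linear change we write $\Pi_\alpha=(f,\eta_1,\eta_2)$, where $\eta_1,\eta_2$ take values in $\kk^2$ and $f$ has $\mu:=n-4\ge D+e+10$ components. As a generic projection of $\Pi_\alpha$, the map $f$ is finite and satisfies
\[\Delta(f)\cap\XX_\Phi=\emptyset,\qquad\dim\Delta(f)\le\max(\dim\Delta,2D-\mu)\le m-1 .\]

For $x=(y,u,t)\in\XX$ put $\hat x:=(1,\iota_Y(y),u,t)$, where $u$ denotes the coordinates \emph{before} the linear change $(A,b)$. Define a map with values in a vector space $E$ by
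\[\beta\colon\XX\times\kk^2\to E,\qquad\beta(x,\lambda):=(f(x),\lambda\otimes\hat x),\]
and choose generic linear forms $\ell_1,\dots,\ell_\mu$ on $E$. By Section~\ref{generic}, $(A,b)$ is generic over all the choices just made, so Lemma~\ref{finite} applies to the closed sets which they define. In particular, $\pr(\Delta(f))$ is closed and misses $\Phi$.

\subsection{An estimate}
We write the points of $\XX=S\times\A2$ as $(p,w)$ with $w=(t,v)$, and we fix an integer $N$ greater than the degree of $f$ in $w$. Let $\mathbb K:=\kk((\tau))$ with its absolute value. For vectors we use the maximum norm, which is invariant under linear changes defined over $\kk$.

Let $x=(p,w)$ and $z=(q,w_z)$ be $\mathbb K$-points of $\XX$ such that $p$ specializes to $p_0\in\Phi$. Choose formal coordinates of $S$ centered at $p_0$, and let $\varepsilon$ be the coordinate vector of $p$. Put $x^*:=(p_0,w)$. If $|p-q|<1$, put also $z^*:=(q-\varepsilon,w_z)$. We call $(x,\lambda)$, $\lambda\in\mathbb K^2$, \emph{dominated} if $|w|\le1$ or $|\lambda|\ge|w|^N$.

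\begin{lemma}\label{estimate}
Let $(x,\lambda)$ be dominated, and let $\sigma:=\beta(x,\lambda)-\beta(z,\lambda')$. In each of the following cases $\sigma$ changes by a vector of norm $\le|\varepsilon||\sigma|$.
\begin{enumerate}
\item $|p-q|\ge1$, or $|w|\le1\le|x-z|$; and we replace $x$ by $x^*$.
\item $|p-q|<1$ and $(z,\lambda')$ is dominated; and we replace $(x,z)$ by $(x^*,z^*)$.
\end{enumerate}
In particular, if $\sigma\ne0$, the specialization of $[\sigma]\in\PP(E)$ does not change.
\end{lemma}
\begin{proof}
(1) The change has norm $\le|\varepsilon|\max(1,|\lambda|)$. There is a coordinate function $g$ with $|g(x)|\le1\le|g(x)-g(z)|$. If $|\lambda-\lambda'|<|\lambda|$, choose $i$ with $|\lambda_i|=|\lambda_i'|=|\lambda|$. Then
\[\lambda_ig(x)-\lambda'_ig(z)=\lambda'_i(g(x)-g(z))+(\lambda_i-\lambda_i')g(x)\]
has norm $\ge|\lambda|$. As $\lambda-\lambda'$ is a part of $\sigma$, we get $|\sigma|\ge|\lambda|$ in any case. This suffices if $|w|>1$. If $|w|\le1$, we also have $|f(x)-f(z)|\ge1$, because $f$ is finite and $\Delta(f)$ misses $\XX_\Phi$.

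(2) By symmetry assume that $|w|\ge|w_z|$, and put $\rho:=\max(1,|w|)$. The identity
\[\lambda_i(g(x)-g(z))=(\lambda_ig(x)-\lambda_i'g(z))-(\lambda_i-\lambda'_i)g(z)\]
gives $|\lambda||p-q|\le|\sigma|$ and $|\lambda||x-z|\le\rho|\sigma|$. Hence the second part of $\sigma$ changes by at most $|\varepsilon|\max(|\lambda-\lambda'|,|\lambda||p-q|)\le|\varepsilon||\sigma|$. The first part changes by at most $|\varepsilon|\rho^{N-1}|x-z|$. For $\rho>1$ this is $\le|\varepsilon||\sigma|$, since $|\lambda|\ge\rho^N$. For $\rho=1$ we have $|x-z|\le|f(x)-f(z)|\le|\sigma|$, again because $\Delta(f)$ misses $\XX_\Phi$.
\end{proof}

\subsection{Mixed maps}
Let $P,P'\colon V\to E$ be morphisms from a smooth affine variety. The \emph{$j$th mixed map} has the $\mu-1$ components $\ell_iP'$ for $i<j$ and $\ell_iP$ for $i>j$. A pair of points of $V$, or a tangent vector, is \emph{nondegenerate} if the differences, respectively the derivatives, of both $P$ and $P'$ are nonzero. It then has a \emph{secant} in $\PP(E)\times\PP(E)$. The secants of tangent vectors are limits of secants of pairs.

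Call a closed subset of $\PP(E)\times\PP(E)$ \emph{small} if it has dimension $\le D+8$ and is defined independently of the $\ell_i$. Since $D+8<\mu-1$, the $\mu-1$ linear forms of a mixed map have no common zero on a small set. This has two consequences.
\begin{itemize}
\item[(M1)] If $P$ and $P'$ are both unbounded at a $\mathbb K$-point, and $([P],[P'])$ specializes into a small set, then the mixed maps are unbounded at this point.
\item[(M2)] Let $V\to Z$ be a morphism and $Z_0\subseteq Z$. Assume that the secant specializes into a fixed small set for all nondegenerate pairs of $\mathbb K$-points such that the image in $Z$ of the first point specializes into $Z_0$. Then, over a neighborhood of $Z_0$, no point belongs to a nondegenerate pair or tangent vector which is collapsed by a mixed map.
\end{itemize}
For (M2), take the closure of the set of secants in $Z\times\PP(E)\times\PP(E)$. Each of its points is the specialization of a $\mathbb K$-point of this set, and its projection to $Z$ is proper.

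\subsection{Proof of Proposition~\ref{local}}
(a) \emph{Preparation.} On $V=\XX\times\kk^2$ take $P:=\beta(x,0)$ and $P':=\beta(x,\lambda)$. Let $H_j$ consist of $\eta_1(x)+\lambda$ and the $j$th mixed map.

The map $H_j$ is finite. Indeed, consider a $\mathbb K$-point where it is bounded. If $x$ is bounded, then so is $\lambda$. Otherwise $P$ and $P'$ are unbounded, since $f$ is finite, and this contradicts (M1).

A degenerate pair or tangent vector is collapsed by $f$. If it is also collapsed by $H_j$, it lies over $\Delta(f)$, because $x$ and $\eta_1(x)+\lambda$ determine $\lambda$. The nondegenerate ones collapsed by $H_j$ form a set of dimension $\le2(D+2)-(\mu-1)\le m-1$. We apply (M2) with $Z=\XX$ and $Z_0=\XX_\Phi$, using Lemma~\ref{estimate}(1) if $|x-z|\ge1$ and Lemma~\ref{estimate}(2) otherwise. The lemma shows that the secants in question specialize into the closure of the secants of the pairs with $x\in\XX_\Phi$. This set has dimension $\le4+(D+2)$, so it is small.

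Hence the closure of the image of $\Delta(H_j)$ in $\XX$ misses $\XX_\Phi$. It is finite over $S$ by Lemma~\ref{finite}. So there is an $s_0\in R$, without zeros on $\Phi$, which belongs to the conductors of $f$ and of all the $H_j$. Put
\[\psi(w):=(t^N,v^N),\quad\lambda(x):=s_0(p)\psi(w),\quad\tilde f_i(x):=\ell_i\beta(x,\lambda(x)).\]
Starting from $\Pi_\alpha$, we replace $f$ by $(\ell_i\beta(x,0))_i$, which is a linear change, and $\eta_1$ by $\tilde\eta_1:=\eta_1+\lambda(x)$, which takes two exchanges. Then we replace $\ell_j\beta(x,0)$ by $\tilde f_j$ for $j=1,\dots,\mu$. These are exchanges, because the differences lie in $s_0\OO$ and the other components contain $H_j(x,\lambda(x))$. Thus
\[\Pi_\alpha\sim\tilde\Pi:=(\tilde f,\tilde\eta_1,\eta_2).\]

(b) \emph{The conductors.} On $V=\XX\times_S\XX$, with points $x=(p,w)$, $x'=(p,w')$, take $P:=\beta(x,\lambda(x))$ and $P':=\beta(x',\lambda(x'))$. Let $H'_j$ consist of the $j$th mixed map and of
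\[\vartheta:=\bigl(\tilde\eta_1(x)+w'-w,\ \eta_2(x')+w'-w\bigr).\]
To obtain sets which do not depend on the $\ell_i$, we regard the value of $s_0$ as an additional free parameter.

If $\vartheta$ and one of $x,x'$ are bounded, then so is the other. If both are unbounded, then (M1) applies, with a set of dimension $\le D+3$. Hence $H'_j$ is finite.

Since $\vartheta$ and one of $x,x'$ determine the other, the degenerate pairs and tangent vectors collapsed by $H'_j$ lie over $\pr(\Delta(f))$. For the nondegenerate ones we apply (M2) with $Z=S$ and $Z_0=\Phi$. Let $(x,x')$ lie over $p$ and $(z,z')$ over $q$. All points whose base point specializes into $\Phi$ are dominated, since $|s_0|=1$ there. According to whether $|p-q|\ge1$ or not, we use case (1) or case (2) of Lemma~\ref{estimate} for both $P$ and $P'$. The secant therefore specializes into the closure of a family of secants with $p\in\Phi$. Its parameters are $(x,x')$, $(z,z')$ and the two values of $s_0$, so it has dimension $\le4+(D+2)+2$ and is small.

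Hence the closure of the image of $\Delta(H'_j)$ in $S$ misses $\Phi$. The same argument with $V=\XX$ and $P=P'$, where $\vartheta$ is not needed, shows that $\tilde f$ is finite and that the closure of $\pr(\Delta(\tilde f))$ misses $\Phi$. Choose $s\in R$, without zeros on $\Phi$, in the conductors of $\tilde f$ and of all the $H'_j$.

(c) \emph{The exchanges.} Let $\iota\equiv\iota'$ modulo $s$. Then
\[\tilde\Pi\circ\iota\ \sim\ \bigl(\tilde f\circ\iota,\ \vartheta\circ(\iota,\iota')\bigr)\ \sim\ \bigl(\tilde f\circ\iota',\ \vartheta\circ(\iota,\iota')\bigr)\ \sim\ \tilde\Pi\circ\iota'.\]
In fact, all components change by multiples of $s$. Since $\iota$, $\iota'$ and $(\iota,\iota')$ are closed embeddings, the ideal $s\,\OO(S\times\A1)$ is contained in $\kk[\tilde f\circ\iota]$, in $\kk[\tilde f\circ\iota']$ and in every $\kk[H'_j\circ(\iota,\iota')]$. \qed

\section{Proof of the Main Theorem}\label{final}

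\subsection{Patching}
For a word $g$, let $\iota_g\colon S\times\A1\to\XX$ be the closed embedding over $S$ which parametrizes the hypersurface $T_g=0$ by $V_g$. If $\epsilon(g)=0$, then $t$ is a polynomial in $F$ on this hypersurface. Hence one exchange gives
\begin{equation}\label{gauge}
\Pi_\alpha\circ\iota_g\sim\Pi_0\circ\iota_g\quad\text{for all }\alpha\in\kk .
\end{equation}
Let $\iota_0$ and $\iota_1$ correspond to the translations with coefficients $0$ and $-1$. They parametrize the fibers $t=0$ and $t=1$.

\begin{proposition}\label{patch}
We have $\Pi_0\circ\iota_0\sim\Pi_0\circ\iota_1$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{local} to the class $\Phi$ of a point $p\in S$. The saturation $W$ of the zero set of $s$ is closed and does not contain $p$. So we find finitely many such triples $(\alpha_i,s_i,W_i)$, $1\le i\le r$, with $\bigcap W_i=\emptyset$. Put $Z_i:=W_{i+1}\cap\dots\cap W_r$. Then $Z_0=\emptyset$, $Z_r=S$ and $Z_{i-1}=W_i\cap Z_i$.

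We consider words whose first letter is a translation. Let $\mathbf a(g)$ be the vector of coefficients of $g$, and let $\mathbf a^*:=(-1,0,\dots,0)$ have the same length. We prove the following by induction on $i$.
\begin{itemize}
\item[$(*)_i$] For every $N$ there is a word $g$ with $\epsilon(g)=0$, $\Pi_0\circ\iota_g\sim\Pi_0\circ\iota_0$ and $\mathbf a(g)\equiv\mathbf a^*$ modulo $I(Z_i)^N$.
\end{itemize}
For $i=0$ take the translation by $0$. For $i=r$ we have $I(Z_r)=0$, hence $\iota_g=\iota_1$, and the proposition follows.

Assume $(*)_{i-1}$. We may suppose that $I(W_i)^N\subseteq s_iR$. Choose successively $N\ll N_1\ll N_2\ll N_3$, and take $g$ as in $(*)_{i-1}$ for the exponent $N_3$. Since $I(Z_{i-1})^{N_3}\subseteq I(W_i)^{N_2}+I(Z_i)^{N_2}$, we can change the coefficients of $g$ to get a word $g'$ with
\[\mathbf a(g')\equiv\mathbf a(g)\bmod I(W_i)^{N_2},\qquad\mathbf a(g')\equiv\mathbf a^*\bmod I(Z_i)^{N_2}.\]
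The words with coefficients $\mathbf a(g)$ and $\mathbf a^*$ both have error zero. By \eqref{AR},
\[\epsilon(g')\in[I(W_i)^{N_1}]\cap[I(Z_i)^{N_2}]\subseteq[I(W_i\cup Z_i)^{N_1}].\]
Proposition~\ref{prolong} extends $g'$ to a word $g''$ with error zero, by letters with coefficients in $I(W_i\cup Z_i)^N$. Then $\mathbf a(g'')\equiv\mathbf a^*$ modulo $I(Z_i)^N$, and $\iota_{g''}\equiv\iota_g$ modulo $s_i$. By \eqref{gauge} and Proposition~\ref{local},
\[\Pi_0\circ\iota_{g''}\sim\Pi_{\alpha_i}\circ\iota_{g''}\sim\Pi_{\alpha_i}\circ\iota_g\sim\Pi_0\circ\iota_g .\]
This proves $(*)_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The changes of coordinates made in Section~\ref{compress} are tame on every fiber. The change made in Section~\ref{graph} induces on the fibers $t=0$ and $t=1$ automorphisms $G_0,G_1$ of $Y\times\A m$, which are products of shears over $Y$ and of affine maps of $\A m$. So Proposition~\ref{patch} says that $\Gamma_0\circ G_0^{-1}\sim\Gamma_1\circ G_1^{-1}$. By Proposition~\ref{alexander} we get $\gamma\sim\gamma_0\circ G_0^{-1}G_1$.

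Every affine map of $\A m$ and every shear over $Y$ extends along $\gamma_0$ to a tame automorphism of $\A n$; for a shear, lift its coefficients from $\OO(Y)$ to $\OO(\A{2e+1})$. Hence $\gamma\sim\gamma_0$. \qed

\section{Problems and Questions}

\subsection{The constant}
The value $15$ is needed only in Section~\ref{exchange}. However, the graph of Section~\ref{graph} cannot be expected to be a forest in codimension three, so the following question seems to need a new idea.

\begin{question}
Does Theorem~\ref{main} hold for $n\ge2\dim Y+m+3$?
\end{question}

\subsection{Arbitrary varieties}
The factor $\A m$ provided the deformation in Section~\ref{deform}, the general position in Section~\ref{graph}, and the second coordinate $V$ in Section~\ref{words}.

\begin{question}
Is there a constant $c_0$ with the following property? If $X$ is a smooth affine variety, $n\ge\dim X+c_0$, and $\Gamma\colon X\times\A1\to\A n\times\A1$ is a closed embedding over $\A1$, then $\Gamma_0\sim\Gamma_1$.
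\end{question}

\end{document}
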